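\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\newtheorem{twr}{Theorem}[section]
\newtheorem{lem}[twr]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[twr]{Remark}

\begin{document}

\title{On the Diameter and the Radius of the Banach-Mazur Compactum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
By John's theorem, two symmetric convex bodies in $\mathbb{R}^n$ are at Banach-Mazur distance at most $n$. We improve this estimate by a constant factor: the distance is at most $0.98n$ for every $n \geq 2$, and at most $\left(\frac{2}{\pi}+o(1)\right)n$ as $n \to \infty$. This answers a question of Lassak and Szarek. Answering another of their questions, we also show that the radius of the symmetric Banach-Mazur compactum is strictly smaller than $\sqrt{n}$ for every $n \geq 2$. Hence the Euclidean ball is never its center.
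\end{abstract}

\footnotetext{
\textbf{Keywords} Banach-Mazur Compactum, John Ellipsoid, Random Rotation, Brascamp-Lieb Inequality\\
\textbf{MSC Classification} 52A21, 52A23, 46B07}

\section{Introduction}

In this paper $n \geq 2$, and a \textit{symmetric convex body} is a compact convex set $K=-K \subseteq \mathbb{R}^n$ that has interior points. Its polar is denoted by $K^\circ$. The \textit{Banach-Mazur distance} of two such bodies is
$$d_{BM}(K,L)=\min\{ r \geq 1 : L \subseteq T(K) \subseteq rL \text{ for some linear operator } T \}.$$
It is unchanged when both bodies are replaced by their polars. After identifying linearly equivalent bodies one obtains the \textit{Banach-Mazur compactum} $\mathfrak{M}^n$, whose points can also be viewed as the $n$-dimensional real normed spaces. Its \textit{diameter} and \textit{radius} are
$$\diam \mathfrak{M}^n=\max_{K,L} d_{BM}(K,L), \qquad \rad \mathfrak{M}^n=\min_{M}\max_{K} d_{BM}(M,K).$$

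In 1948 John \cite{john} proved that every symmetric convex body is within distance $\sqrt{n}$ of the Euclidean ball. Consequently
\begin{equation}
\label{johnbounds}
\rad \mathfrak{M}^n \leq \sqrt{n} \qquad \text{and} \qquad \diam \mathfrak{M}^n \leq n.
\end{equation}
The random polytopes of Gluskin \cite{gluskin} show that $\diam \mathfrak{M}^n \geq cn$ for an absolute constant $c>0$, so both estimates have the correct order. The exact values are known only in the plane, where Stromquist \cite{stromquist} found the radius $\sqrt{3/2}$ and the diameter $\frac{3}{2}$.

Much better estimates are available for special pairs of bodies, often by means of random orthogonal operators (see \cite{benyamini}, \cite{bourgain}, \cite{davis} and the monograph \cite{tomczak}). Far less is known for arbitrary pairs. A theorem of Jim\'enez and Nasz\'odi \cite{jimenez} implies that the distance is smaller than $n$ if one of the bodies is smooth or strictly convex. Kobos \cite{kobos} gave a quantitative version, in which the gain depends on the smoothness. In $\mathbb{R}^3$, only the cube and the octahedron are at distance $\sqrt{3}$ from the ball \cite{grundbacher}, and their mutual distance is $\frac{9}{5}$ \cite{kv}. This gives $\diam \mathfrak{M}^3<3$, but no explicit bound. The recent survey of Lassak and Szarek \cite[Section 3.2]{survey} lists the following two questions as open. Is there a universal constant $\theta<1$ with $\diam \mathfrak{M}^n \leq \theta n$ (Problem 5 there)? Is $\rad \mathfrak{M}^n<\sqrt{n}$ for $n \geq 3$ (Problem 7(i) there)?

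Our aim is to answer both questions in the affirmative. In Section \ref{sectfixed} we prove that $\diam \mathfrak{M}^n \leq 0.98n$ for all $n \geq 2$ (Theorem \ref{twrfixed}). The argument resembles one used by Kobos and Varivoda \cite{kv} to find the distance between the four-dimensional cube and cross-polytope. They translate an inclusion into a statement about which sign vectors, called \emph{strings}, have a large scalar product with which rows of a matrix, and then they count such pairs. Our count applies to arbitrary bodies. The reason it works is that a nearly extremal point of a body in John's position is close to a string in the coordinates given by the contact points. These coordinates are redundant, so the counting is done with the Brascamp-Lieb inequality.

In Section \ref{secthigh} we obtain a much better constant in high dimensions, namely
$$\diam \mathfrak{M}^n \leq \frac{2}{\pi}n+Cn^{49/50}$$
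(Theorem \ref{twrhigh}). Here we split the space into three orthogonal blocks, and rotate and rescale each of them separately. Two blocks turn out to be negligible. On the third one, a maximum over strings contributes the factor $\sqrt{2/\pi}$ to the norm of the operator and to the norm of its inverse.

Section \ref{sectradius} deals with the radius. For a body at distance exactly $\sqrt{n}$ from the ball, the contact points are determined by strings, so there are boundedly many of them. This allows us to construct one perturbation of the ball that is closer than $\sqrt{n}$ to every symmetric convex body (Theorem \ref{twrradius}).

We write $|\cdot|$ for the Euclidean norm, $B$ for its unit ball, $\sigma$ for the uniform probability measure on the sphere $S^{n-1}$, and $P_F$ for the orthogonal projection onto a subspace $F$. A symmetric convex body $K$ is in \textit{John's position} if $B$ is the ellipsoid of maximal volume in $K$. Every body has a linear image in this position. By \cite{john}, there are then unit vectors $u_i$ and weights $c_i>0$ such that
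\begin{equation}
\label{john}
\sum_i c_i\, u_i \otimes u_i=I, \qquad \sum_i c_i=n, \qquad |\langle z,u_i \rangle| \leq 1 \ \text{ for } z \in K.
\end{equation}
In particular $B \subseteq K \subseteq \sqrt{n}B$.

\section{The diameter in a fixed dimension}
\label{sectfixed}

To explain the argument, consider first the cube $[-1,1]^n$, the cross-polytope and a random orthogonal operator $O$. The rotated cube lies in the cross-polytope dilated by $\tau n$ if $\langle Oz,y \rangle \leq \tau n$ for all strings $z,y \in \{-1,1\}^n$. There are $4^n$ pairs of strings, and each of them violates this inequality with probability roughly $(1-\tau^2)^{n/2}$. For $\tau$ close to $1$ there is therefore a rotation with no violating pair.

For a general symmetric convex body $K$, we replace the set of strings by the function
$$F_K(w)=\max_{z \in K} \exp\left(40\langle w,z \rangle-10|z|^2\right), \qquad w \in \mathbb{R}^n.$$
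It is even and log-convex. The next lemma says that a body in John's position behaves as if it had about $2^n$ strings. We use the Brascamp-Lieb inequality in the geometric form of Ball \cite{ball}: if $u_i$, $c_i$ are as in \eqref{john} and $\psi \geq 0$ is integrable on $\mathbb{R}$, then
$$\int_{\mathbb{R}^n} \prod_i \psi(\langle w,u_i \rangle)^{c_i}\,dw \leq \left( \int_{\mathbb{R}} \psi \right)^n.$$
It was applied in a similar way to the Wills functional in \cite{wills}. By $\omega_n$ we denote the surface area of $S^{n-1}$.

\begin{lem}
\label{lemcount}
Let $n \geq 3$ and let $K \subseteq \mathbb{R}^n$ be a symmetric convex body in John's position. Then
$$\int_{S^{n-1}} F_K(\sqrt{n}\,\theta)\,d\sigma(\theta) \leq \frac{80}{79}\cdot\frac{2.004^n\, e^{30n}}{\omega_n}\left(\frac{2\pi}{40n}\right)^{\frac{n-1}{2}}.$$
\end{lem}

\emph{Proof.} We estimate the integral $J=\int_{\mathbb{R}^n} F_K(w)e^{-20|w|^2}dw$ from both sides. Let
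$$\psi(s)=\max_{|t| \leq 1} e^{40st-10t^2-20s^2}=
\begin{cases} e^{20s^2} & \text{for } |s| \leq \frac12,\\ e^{10-20(|s|-1)^2} & \text{for } |s| \geq \frac12. \end{cases}$$
Expanding $\langle w,z \rangle$, $|z|^2$ and $|w|^2$ by means of \eqref{john}, we get
$$F_K(w)e^{-20|w|^2} \leq \prod_i \psi(\langle w,u_i \rangle)^{c_i}.$$
Since $20s^2 \leq 10s$ on $[0,\frac12]$, we also have
$$\int_{\mathbb{R}} \psi \leq 2e^{10}\sqrt{\frac{2\pi}{40}}+\frac{e^5}{5} \leq 2.004\,e^{10}\sqrt{\frac{2\pi}{40}}.$$
Thus the Brascamp-Lieb inequality gives
\begin{equation}
\label{upperJ}
J \leq 2.004^n\,e^{10n}\left(\frac{2\pi}{40}\right)^{\frac n2}.
\end{equation}

Now let $m(\rho)=\int F_K(\rho\theta)\,d\sigma(\theta)$ and $r=\sqrt{n}$. Log-convexity and the Cauchy-Schwarz inequality yield $m(r+s)m(r-s) \geq m(r)^2$ for $0 \leq s \leq r$. We write $J$ in polar coordinates, keep only the radii in $[0,2r]$, and apply the AM-GM inequality to each pair of radii $r \pm s$. This gives
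$$J \geq \omega_n r^{n-1}e^{-20n}m(r)\int_{-r}^{r}\left(1-\frac{s^2}{n}\right)^{\frac{n-1}{2}}e^{-20s^2}ds.$$
As $n \geq 3$, Bernoulli's inequality shows that $(1-\frac{s^2}{n})^{(n-1)/2} \geq 1-\frac{s^2}{2}$ on $[-r,r]$. Outside this interval $1-\frac{s^2}{2}$ is negative. Hence the last integral is at least
$$\int_{\mathbb{R}}\left(1-\frac{s^2}{2}\right)e^{-20s^2}ds=\frac{79}{80}\sqrt{\frac{2\pi}{40}}.$$
A comparison with \eqref{upperJ} finishes the proof. \qed

\medskip

The second lemma shows that a single pair of points with a large scalar product is already detected by these functions.

\begin{lem}
\label{lempair}
Let $K,K' \subseteq \sqrt{n}B$ be symmetric convex bodies such that $\langle z,y \rangle \geq 0.98n$ for some $z \in K$ and $y \in K'$. Then
$$\int_{S^{n-1}} F_K(\sqrt{n}\,\theta)F_{K'}(\sqrt{n}\,\theta)\,d\sigma(\theta) \geq \frac{2e^{59.595n}}{\omega_n}\left(\frac{2\pi}{81n}\right)^{\frac{n-1}{2}}.$$
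\end{lem}

\emph{Proof.} Put $\tau=0.98$. After shortening $z$ we may assume that $\langle z,y \rangle=\tau n$. The vector $x=z+y$ satisfies
$$|z|^2+|y|^2=|x|^2-2\tau n \qquad \text{and} \qquad \sqrt{\tau n} \leq \frac{|x|}{2} \leq \sqrt{n}.$$
Choose coordinates so that $x$ lies on the first axis. Testing the two maxima with the pairs $\pm(z,y)$, we see that the logarithm of the integrand is at least $40$ times
\begin{align*}
\sqrt{n}|x||\theta_1|-\frac{|x|^2}{4}+\frac{\tau n}{2}
&=n+\frac{\tau n}{2}-\left(\sqrt{n}-\frac{|x|}{2}\right)^2-\sqrt{n}|x|(1-|\theta_1|)\\
&\geq n\left(1+\frac{\tau}{2}-(1-\sqrt{\tau})^2\right)-2n(1-|\theta_1|).
\end{align*}
Since $(1-\sqrt{\tau})^2<0.00011$, the integrand is at least $e^{59.595n}e^{-80n(1-|\theta_1|)}$.

We parametrize the two hemispheres by $\theta=(\pm 1,v)/\sqrt{1+|v|^2}$, where $v \in \mathbb{R}^{n-1}$. Then $1-|\theta_1| \leq \frac{|v|^2}{2}$, and the surface element has density $(1+|v|^2)^{-n/2} \geq e^{-n|v|^2/2}$. Therefore
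$$\int_{S^{n-1}} e^{-80n(1-|\theta_1|)}d\sigma(\theta) \geq \frac{2}{\omega_n}\int_{\mathbb{R}^{n-1}}e^{-81n|v|^2/2}dv=\frac{2}{\omega_n}\left(\frac{2\pi}{81n}\right)^{\frac{n-1}{2}},$$
as required. \qed

\medskip

It remains to compare the two estimates.

\begin{twr}
\label{twrfixed}
For every $n \geq 2$ and all symmetric convex bodies $K,L \subseteq \mathbb{R}^n$ we have $d_{BM}(K,L) \leq 0.98n$.
\end{twr}

\emph{Proof.} The planar case follows from \cite{stromquist}, so let $n \geq 3$. We may assume that $K$ and $L^\circ$ are in John's position. Then $L \subseteq B \subseteq O(K)$ for every orthogonal operator $O$, and it suffices to find $O$ with $O(K) \subseteq 0.98nL$.

Suppose that there is none. Then Lemma \ref{lempair} applies to $O(K)$ and $L^\circ$ for every $O$. We average its conclusion over the Haar measure. As $F_{O(K)}(w)=F_K(O^{-1}w)$, the left-hand side becomes the product of the spherical means of $F_K$ and $F_{L^\circ}$. By Lemma \ref{lemcount},
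$$\frac{2e^{59.595n}}{\omega_n}\left(\frac{2\pi}{81n}\right)^{\frac{n-1}{2}} \leq \left(\frac{80}{79}\right)^2\frac{2.004^{2n}e^{60n}}{\omega_n^2}\left(\frac{2\pi}{40n}\right)^{n-1}.$$
Stirling's estimate $\Gamma(x) \leq \sqrt{2\pi}\,x^{x-\frac12}e^{-x+\frac{1}{12x}}$ gives
$$\omega_n=\frac{2\pi^{n/2}}{\Gamma(n/2)} \geq \sqrt{2}\left(\frac{2\pi}{n}\right)^{\frac{n-1}{2}}e^{\frac n2-\frac{1}{6n}}.$$
Combining the last two inequalities we arrive at
$$2\sqrt{2}\left(\frac{79}{80}\right)^2e^{-\frac{1}{6n}} \leq \frac{40}{9}q^n, \qquad \text{where } q=\frac{9}{40}\cdot 2.004^2\,e^{-0.095}<0.83.$$
For $n \geq 3$ the left-hand side exceeds $2.6$, while the right-hand side is smaller than $\frac{40}{9}\cdot 0.83^3<2.55$. This contradiction proves the theorem. \qed

\section{The diameter in high dimensions}
\label{secthigh}

The operator found in the previous section improves only one of the two inclusions. We now improve both. Splitting the space along the axes of one ellipsoid relative to another, and rotating the pieces at random, is a technique known from the work of Bourgain and Milman \cite{bourgain}. What we need in addition is a dichotomy between a body and its polar (Lemma \ref{lemregular}). It allows the pieces to be matched so that only one of them matters.

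The letters $c,C,C_0,C_1$ denote positive absolute constants. For a compact set $A=-A$ in a $k$-dimensional Euclidean space we put
$$r(A)=\max_{x \in A}|x|, \qquad h_A(y)=\max_{x \in A}\langle x,y \rangle, \qquad \ell(A)=\mathbb{E}\,h_A(g),$$
where $g$ is a standard Gaussian vector. By $w(A)$ we denote the mean of $h_A$ over the unit sphere of this space. Thus $\ell(A)=w(A)\,\mathbb{E}|g|$, where $\sqrt{k-1} \leq \mathbb{E}|g| \leq \sqrt{k}$. The quantity $\ell(A)$ does not depend on the ambient space. It is monotone and additive with respect to Minkowski sums. It also satisfies $\ell(A) \leq r(A)\sqrt{k}$, and $\ell(S(A)) \leq \|S\|\,\ell(A)$ for every linear operator $S$.

We rely on three classical results, all of which can be found in \cite{agm} (see also \cite{pisier}).
\begin{enumerate}[(a)]
\item (Sudakov's inequality.) The set $A$ contains an $\varepsilon$-net with at most $\exp(C\ell(A)^2/\varepsilon^2)$ elements.
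\item (Concentration on the sphere.) A $1$-Lipschitz function on $S^{k-1}$ exceeds its mean by more than $t$ on a set of measure at most $2\exp(-ckt^2)$.
\item (The estimate of Figiel, Tomczak-Jaegermann, Lewis and Pisier.) For every symmetric convex body $K \subseteq \mathbb{R}^n$ there is an ellipsoid $\mathcal{E}$ such that
$$\ell(S(K)) \leq \Lambda \quad \text{and} \quad \ell(S(K)^\circ) \leq \Lambda, \qquad \text{where } \Lambda=C\sqrt{n\log n},$$
for every linear operator $S$ with $S(\mathcal{E})=B$. The ellipsoid $\mathcal{E}^\circ$ then has the same property for $K^\circ$.
\end{enumerate}

The first lemma is a variant of the Chevet-type inequality for random rotations (compare \cite{benyamini}, \cite{davis}). We include the standard argument because we need the coefficient $1$ in the main term.

\begin{lem}
\label{lemblock}
Let $E,E'$ be $k$-dimensional Euclidean spaces, and let $A \subseteq E$, $A' \subseteq E'$ be compact symmetric sets with $r(A) \leq 1$ and $r(A') \leq 2$. Assume that $w(A) \leq \varepsilon^2$ and $k\varepsilon^2 \geq 1$, where $\varepsilon>0$. Then, with probability greater than $\frac12$, a uniformly distributed linear isometry $O:E \to E'$ satisfies
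$$\langle Ox,y \rangle \leq w(A')+C_0\varepsilon \quad \text{for all } x \in A,\ y \in A'.$$
\end{lem}

\emph{Proof.} We have $\ell(A) \leq \varepsilon^2\sqrt{k}$, so by (a) the set $A$ contains an $\varepsilon$-net with at most $\exp(Ck\varepsilon^2)$ elements. The function $h_{A'}$ is non-negative and $2$-Lipschitz, and the points of the net have norm at most $1$. By (b), for each point $x$ of the net the inequality $h_{A'}(Ox) \leq w(A')+C_1\varepsilon$ fails with probability at most $2\exp(-cC_1^2k\varepsilon^2/4)$. If $C_1$ is large enough, these probabilities add up to less than $\frac12$. Passing from the net to the whole of $A$ costs at most $2\varepsilon$. \qed

\medskip

From now on we write
$$\delta=n^{-1/50} \qquad \text{and} \qquad \widehat{K}=\frac{1}{\sqrt{n}}K^\circ.$$
We say that a symmetric convex body in $\mathbb{R}^n$ is \emph{$b$-regular} if it has a linear image $K$ for which there is a subspace $W$ with $\dim W \leq b$ such that
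\begin{enumerate}[(i)]
\item $r(K) \leq 1$ and $r(\widehat{K}) \leq 2$,
\item $\ell(P_{W^\perp}K) \leq \delta^8\sqrt{n}$ and $\ell(P_W\widehat{K}) \leq \delta^8\sqrt{n}$,
\item $\ell(P_F\widehat{K}) \leq \sqrt{\frac{2}{\pi}\dim F}+\delta^8\sqrt{n}$ for every subspace $F$.
\end{enumerate}
For large $n$, the cross-polytope satisfies these conditions with $W=\{0\}$, and the cube satisfies them with $W=\mathbb{R}^n$. The next lemma shows that such a balance between a body and its polar always holds.

\begin{lem}
\label{lemregular}
Let $n$ be larger than a certain absolute constant. For every symmetric convex body $K \subseteq \mathbb{R}^n$ there is an integer $0 \leq b \leq n$ such that $K$ is $b$-regular and $K^\circ$ is $(n-b)$-regular.
\end{lem}

\emph{Proof.} Let $s=n^{-1/6}$. Since $\delta^8=n^{-4/25}$ and $\frac{4}{25}<\frac16$, for large $n$ we have
\begin{equation}
\label{large}
s\Lambda+s\sqrt{n} \leq \delta^8\sqrt{n}.
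\end{equation}
For two ellipsoids $\mathcal{A},\mathcal{D}$, let $\nu(\mathcal{A},\mathcal{D})$ be the number of semi-axes of $\mathcal{A}$ that are longer than $s$ in the Euclidean structure with the unit ball $\mathcal{D}$. Note that $\nu(\mathcal{A}^\circ,\mathcal{D}^\circ)=\nu(\mathcal{D},\mathcal{A})$.

Let $\mathcal{E}$ be the ellipsoid from (c). Let $\mathcal{J}$ be the ellipsoid of maximal volume in $K$, and $\mathcal{L}$ the ellipsoid of minimal volume containing $K$. Put
$$N=\nu(\mathcal{E},\mathcal{L}), \qquad N'=\nu(\mathcal{E}^\circ,\mathcal{J}^\circ)=\nu(\mathcal{J},\mathcal{E}).$$

\textbf{Claim.} The body $K$ is $\min\{N,n-N'\}$-regular.

The lemma follows from the Claim with $b=N$. Indeed, replacing $K,\mathcal{E}$ by $K^\circ,\mathcal{E}^\circ$ interchanges $N$ and $N'$, so $K^\circ$ is $\min\{N',n-N\}$-regular.

To prove the Claim we may assume that $\mathcal{L}=B$, which means that $K^\circ$ is in John's position. Write $\mathcal{E}=D(B)$ with a positive definite operator $D$. Let $W_0$ be the $N$-dimensional subspace spanned by the eigenvectors of $D$ with eigenvalues greater than $s$. By (c) we have $\ell(D^{-1}K) \leq \Lambda$ and $\ell(DK^\circ) \leq \Lambda$. Since $\|P_{W_0^\perp}D\| \leq s$ and $\|P_{W_0}D^{-1}\| \leq s^{-1}$, it follows that
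\begin{equation}
\label{split}
\ell(P_{W_0^\perp}K) \leq s\Lambda, \qquad \ell(P_{W_0}K^\circ) \leq s^{-1}\Lambda.
\end{equation}

By the definition of $N'$, there is an $N'$-dimensional subspace $H$ with $s(\mathcal{E} \cap H) \subseteq \mathcal{J} \subseteq K$. Also $s(B \cap W_0) \subseteq \mathcal{E}$. Hence the subspace $U=W_0 \cap H$ satisfies $s^2(B \cap U) \subseteq K$, or equivalently
\begin{equation}
\label{short}
r(P_UK^\circ) \leq s^{-2}.
\end{equation}
We define $W=W_0 \cap U^\perp$. As $\dim U \geq N+N'-n$, we have $\dim W \leq \min\{N,n-N'\}$. Let $S=P_{U^\perp}+sP_U$ and $K_1=S(K)$. Then
$$K_1^\circ=S^{-1}(K^\circ), \qquad S^{-1}=I+(s^{-1}-1)P_U.$$
We shall verify (i)--(iii) for $K_1$ and $W$, using that $\sqrt{n}=s^{-3}$.

Clearly $K_1 \subseteq B$. By \eqref{short} we have $r(K_1^\circ) \leq \sqrt{n}+s^{-3}=2\sqrt{n}$, which proves (i).

Next, $P_{W^\perp}S=P_{W_0^\perp}+sP_U$ and $P_WS^{-1}=P_W$. Therefore \eqref{split} gives
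$$\ell(P_{W^\perp}K_1) \leq s\Lambda+s\sqrt{n}, \qquad \ell(P_W\widehat{K_1}) \leq s^2\Lambda,$$
and (ii) follows from \eqref{large}.

Finally, let $u_i,c_i$ be as in \eqref{john} for the body $K^\circ$. The value of $h_{K^\circ}(x)$ is at most a maximum over strings:
$$h_{K^\circ}(x) \leq \max_{\epsilon_i=\pm1}\sum_i c_i\epsilon_i\langle x,u_i \rangle=\sum_i c_i|\langle x,u_i \rangle|.$$
We substitute $x=P_Fg$ and use $\sum_i c_i|P_Fu_i|^2=\dim F$. By the Cauchy-Schwarz inequality,
$$\ell(P_FK^\circ) \leq \sqrt{\frac{2}{\pi}}\sum_i c_i|P_Fu_i| \leq \sqrt{\frac{2}{\pi}\,n\dim F}.$$
(For $F=\mathbb{R}^n$ this is the known fact that the cube has the largest mean width among symmetric bodies in John's position.) Moreover, \eqref{split} yields
$$\ell(P_FK_1^\circ) \leq \ell(P_FK^\circ)+s^{-1}\ell(P_UK^\circ) \leq \ell(P_FK^\circ)+s^{-2}\Lambda.$$
Dividing by $\sqrt{n}$ and using \eqref{large} once more, we obtain (iii). \qed

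\medskip

We can now assemble the operator.

\begin{twr}
\label{twrhigh}
There is an absolute constant $C$ such that all symmetric convex bodies $K,L \subseteq \mathbb{R}^n$ satisfy
$$d_{BM}(K,L) \leq \frac{2}{\pi}n+Cn^{49/50}.$$
\end{twr}

\emph{Proof.} In view of \eqref{johnbounds} we may assume that $n$ is large. Let $b$ and $b'$ be the numbers given by Lemma \ref{lemregular} for $K$ and $L$. If $b+b'>n$, we replace both bodies by their polars. This preserves the distance, and the new numbers $n-b$, $n-b'$ have sum smaller than $n$. So we may assume that $K$ and $L$ satisfy (i)--(iii) with subspaces $W_K$ and $W_L$ such that $\dim W_K+\dim W_L \leq n$.

Choose two orthogonal decompositions
$$\mathbb{R}^n=E_1 \oplus E_2 \oplus E_3=F_1 \oplus F_2 \oplus F_3$$
with $E_1=W_K$, $F_2=W_L$ and $\dim E_j=\dim F_j=k_j$ for $j=1,2,3$. Let $P_j$ and $Q_j$ be the orthogonal projections onto $E_j$ and $F_j$. By (ii), each of the six sets
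\begin{equation}
\label{six}
P_1\widehat{K}, \quad Q_1L, \qquad P_2K, \quad Q_2\widehat{L}, \qquad P_3K, \quad Q_3L
\end{equation}
has $\ell \leq \delta^8\sqrt{n}$.

First we get rid of the blocks of small dimension. Fix an index $j_0$ with $k_{j_0} \geq \frac n3$. Whenever $k_j<\delta^8n$, we add $E_j$ to $E_{j_0}$, add $F_j$ to $F_{j_0}$, and discard the index $j$. We keep the same notation for the new blocks, and below we consider only the remaining indices. All of them satisfy $k_j \geq \delta^8n$.

At most $2\delta^8n$ dimensions have been added to the block $j_0$. By (i), the value of $\ell$ for its two sets in \eqref{six} has grown by at most $2\sqrt{2\delta^8n}$. Now we divide by $\sqrt{k_j-1}$, which is at least $\frac12\sqrt{n}$ for $j=j_0$ and at least $\frac12\delta^4\sqrt{n}$ otherwise. We find that every remaining set in \eqref{six} has $w \leq 8\delta^4$, where $w$ is computed within its block. Thus for $\varepsilon=3\delta^2$ all these sets have $w \leq \varepsilon^2$, and also $k_j\varepsilon^2 \geq 1$. Furthermore, (iii) gives
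$$w(P_3\widehat{K}),\ w(Q_3\widehat{L}) \leq \frac{\sqrt{2k_3/\pi}+\delta^8\sqrt{n}}{\sqrt{k_3-1}} \leq \sqrt{\frac{2}{\pi}}+\varepsilon.$$

For a linear isometry $O_j:E_j \to F_j$ let
$$\alpha_j=\max_{x \in K,\ y \in \widehat{L}}\langle O_jP_jx,Q_jy \rangle, \qquad \beta_j=\max_{x \in L,\ y \in \widehat{K}}\langle O_j^{-1}Q_jx,P_jy \rangle.$$
By (i) we always have $\alpha_j,\beta_j \leq 2$. We apply Lemma \ref{lemblock} to the pair $(Q_1L,P_1\widehat{K})$ in the first block and to $(P_2K,Q_2\widehat{L})$ in the second. In the third block we apply it to both $(P_3K,Q_3\widehat{L})$ and $(Q_3L,P_3\widehat{K})$. These last two events intersect, because each has probability greater than $\frac12$. We obtain isometries with
$$\beta_1 \leq C\delta^2, \qquad \alpha_2 \leq C\delta^2, \qquad \alpha_3,\beta_3 \leq \sqrt{\frac{2}{\pi}}+C\delta^2.$$

Finally, we define
$$T=\delta\,O_1P_1+\delta^{-1}O_2P_2+O_3P_3,$$
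so that
$$T^{-1}=\delta^{-1}O_1^{-1}Q_1+\delta\,O_2^{-1}Q_2+O_3^{-1}Q_3,$$
where the discarded terms are omitted. Both $\delta\alpha_1+\delta^{-1}\alpha_2+\alpha_3$ and $\delta^{-1}\beta_1+\delta\beta_2+\beta_3$ are at most $\rho=\sqrt{2/\pi}+(2C+2)\delta$. This means that
$$T(K) \subseteq \rho\sqrt{n}\,L \qquad \text{and} \qquad T^{-1}(L) \subseteq \rho\sqrt{n}\,K.$$
Hence $d_{BM}(K,L) \leq \rho^2n$, which is the desired estimate. \qed

\begin{remark}
Together with \cite{gluskin}, Theorem \ref{twrhigh} places all limit points of the sequence $\frac1n\diam \mathfrak{M}^n$ in an interval $[c,\frac{2}{\pi}]$ with $c>0$. We do not claim that $\frac{2}{\pi}$ is optimal, and we do not know whether this sequence converges.
\end{remark}

\section{Convex bodies that are better centers than the ball}
\label{sectradius}

In this section $n \geq 2$ is fixed and $m=2^n$. We look for a small perturbation of $B$ that bulges towards the longest points of a given body and is dented near its shortest boundary points. The difficulty is that a single perturbation has to serve all bodies.

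We call a pair $(X,Y)$ of non-empty symmetric subsets of $S^{n-1}$ \emph{admissible} if both sets have at most $m$ elements and $|\langle x,y \rangle| \leq \frac{1}{\sqrt{n}}$ for all $x \in X$, $y \in Y$. The first lemma is essentially contained in the analysis of the equality case by Grundbacher and Kobos \cite{grundbacher}, and we repeat their short argument.

\begin{lem}
\label{lemcontact}
Let $K$ be a symmetric convex body with $B \subseteq K \subseteq \sqrt{n}B$ and $d_{BM}(K,B)=\sqrt{n}$. Then the sets
$$X=\{x \in S^{n-1} : \sqrt{n}\,x \in K\}, \qquad Y=S^{n-1} \cap \bd K$$
form an admissible pair.
\end{lem}

\emph{Proof.} At a point $y \in Y$ the tangent hyperplane of $B$ supports $K$. Hence $|\langle x,y \rangle| \leq \frac{1}{\sqrt{n}}$ for all $x \in X$.

Since $B$ realizes the distance to $K$, we can use Ader's characterization of distance ellipsoids \cite[Theorem 1.2]{grundbacher}. It provides finitely many points $x_i \in X$, $y_j \in Y$ and positive weights with $\sum_i \lambda_i=\sum_j \mu_j=1$ such that
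$$\sum_i \lambda_i\,x_i \otimes x_i=\sum_j \mu_j\,y_j \otimes y_j.$$
This symmetric operator $A$ satisfies $\tr A=1$ and $\tr A^2=\sum_{i,j}\lambda_i\mu_j\langle x_i,y_j \rangle^2 \leq \frac1n$. Thus $A=\frac1nI$.

For every $y \in Y$ we now get $\sum_i \lambda_i\langle x_i,y \rangle^2=\frac1n$, so all the numbers $\sqrt{n}\langle x_i,y \rangle$ are equal to $\pm1$. Choose a basis among the vectors $x_i$. Then $y$ is determined by a string of $n$ signs, and so $Y$ has at most $2^n$ elements. The same reasoning applies to $X$. \qed

\medskip

The shape of the perturbation comes from a random coloring of a fine net.

\begin{lem}
\label{lemuniversal}
There is a smooth even function $f:S^{n-1} \to \mathbb{R}$ with the following property. For every admissible pair $(X,Y)$ there is an orthogonal operator $O$ such that $f>0$ on $O(X)$ and $f<0$ on $O(Y)$.
\end{lem}

\emph{Proof.} Let $0<t<\frac{1}{20}$, and let $Z \subseteq S^{n-1}$ be a maximal symmetric set whose points are at mutual distances at least $t$. Every point of the sphere is within $t$ of $Z$. By a comparison of volumes, $Z$ has at most $(3/t)^n$ points, and a ball of radius $3t$ contains at most $7^n$ of them.

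To each pair $\pm z \in Z$ we assign an independent uniform random sign $\epsilon_z=\epsilon_{-z}$. Let $\varphi \geq 0$ be a smooth function that is positive on $[0,t^2]$ and vanishes on $[4t^2,\infty)$. We put
$$f(x)=\sum_{z \in Z}\epsilon_z\,\varphi(|x-z|^2).$$
If all points of $Z$ within $2t$ of $x$ carry the same sign, then $f(x)$ is non-zero and has this sign.

The two sets of an admissible pair are at distance at least $\sqrt{2-\sqrt{2}}>\frac34$. Moving their points by at most $t$, in a symmetric way, we obtain symmetric sets $X',Y' \subseteq Z$ at distance greater than $6t$. At most $(3/t)^{2mn}$ pairs $(X',Y')$ arise in this way. Let us fix one of them. We call an orthogonal operator $O$ \emph{good} for this pair if $\epsilon_z=1$ for all $z$ within $3t$ of $O(X')$ and $\epsilon_z=-1$ for all $z$ within $3t$ of $O(Y')$. A good operator has the required property for every admissible pair that was moved to $(X',Y')$. A fixed operator is good with probability at least $p=2^{-2m \cdot 7^n}$, and this number does not depend on $t$.

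Let $V=X' \cup Y'$. Take a maximal family of orthogonal operators $O_1,\ldots,O_k$ for which the sets $O_j(V)$ are at mutual distances greater than $6t$. For a fixed $j$, the operators $O$ such that $O(V)$ comes within $6t$ of $O_j(V)$ have Haar measure at most $(2m)^2$ times the measure of a cap of radius $6t$. This is at most $a_nt$, where $a_n$ depends only on $n$. By maximality, $k \geq \frac{1}{a_nt}$.

The events that $O_j$ is good depend on disjoint sets of signs, so they are independent. Consequently, the probability that some pair $(X',Y')$ has no good operator is at most
$$\left(\frac{3}{t}\right)^{2mn}(1-p)^{1/(a_nt)}.$$
This is smaller than $1$ when $t$ is small enough. \qed

\medskip

A compactness argument now completes the construction.

\begin{twr}
\label{twrradius}
For every $n \geq 2$ there is a symmetric convex body $M \subseteq \mathbb{R}^n$ such that $d_{BM}(M,K)<\sqrt{n}$ for all symmetric convex bodies $K \subseteq \mathbb{R}^n$. In particular, $\rad \mathfrak{M}^n<\sqrt{n}$.
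\end{twr}

\emph{Proof.} Let $f$ be the function from Lemma \ref{lemuniversal}, and let $M_\varepsilon$ be the symmetric star body with the radial function $e^{\varepsilon f}$. As $\varepsilon \to 0$, its boundary tends to the sphere in the $C^2$ sense. Thus $M_\varepsilon$ is convex for small $\varepsilon$. We shall show that $M_\varepsilon$ has the required property for all sufficiently small $\varepsilon>0$.

Otherwise there are positive numbers $\varepsilon_j \to 0$ and bodies $K_j$ in John's position with $d_{BM}(M_{\varepsilon_j},K_j) \geq \sqrt{n}$. We may assume that $K_j$ converge to a body $K$. Then $B \subseteq K \subseteq \sqrt{n}B$, and $d_{BM}(K,B)=\sqrt{n}$ by continuity. The radial functions $\rho_j$ of $K_j$ converge uniformly to the radial function $\rho$ of $K$. By Lemmas \ref{lemcontact} and \ref{lemuniversal}, after applying one orthogonal operator to $K$ and to all $K_j$, we have
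$$f>0 \ \text{ on } \{\rho=\sqrt{n}\} \qquad \text{and} \qquad f<0 \ \text{ on } \{\rho=1\}.$$

We claim that for large $j$
\begin{equation}
\label{sandwich}
1<\rho_j\,e^{-\varepsilon_jf}<\sqrt{n} \quad \text{ on } S^{n-1}.
\end{equation}
On the set $\{f<0\}$ the first inequality holds because $\rho_j \geq 1$. On the compact set $\{f \geq 0\}$ we have $\rho>1$, so there it follows from the uniform convergence. In the same way, the second inequality holds on $\{f>0\}$ because $\rho_j \leq \sqrt{n}$, and on $\{f \leq 0\}$ because $\rho<\sqrt{n}$ there.

By \eqref{sandwich} we have $M_{\varepsilon_j} \subseteq K_j \subseteq rM_{\varepsilon_j}$ for some $r<\sqrt{n}$, which contradicts the choice of $K_j$. This proves the first assertion. The second one follows from the compactness of $\mathfrak{M}^n$. \qed

\medskip

The ball is at distance $\sqrt{n}$ from the cube, so Theorem \ref{twrradius} shows that it is not a center of $\mathfrak{M}^n$ in any dimension $n \geq 2$. Our argument gives no useful estimate of the gain. In particular, it leaves open the stronger question \cite[Problem 7(ii)]{survey} of whether $\rad \mathfrak{M}^n \leq \theta\sqrt{n}$ for a universal constant $\theta<1$.

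\end{document}
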